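\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\fz}{\mathfrak{z}}
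\newcommand{\so}{\mathfrak{so}}
\newcommand{\sll}{\mathfrak{sl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[A reflection principle for Fourier coefficients]{A reflection principle for Fourier coefficients and non-vanishing of central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to a Fourier coefficient of a cuspidal representation a set of `frequencies', which lie in the Lie algebra over a finite field. For two families of coefficients on even orthogonal groups, a hidden reflection turns the frequencies supplied by the Whittaker coefficient into elliptic ones. It follows that every generic cuspidal representation of split $\SO_{2n}$, $n\ge6$, has non-zero Bessel periods against infinitely many generic cuspidal representations of $\SO_{m+1}$, where $m$ is the largest even integer not exceeding $n-4$.

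This gives non-vanishing of central values for $\SO_{m+1}$-twists of orthogonal $L$-functions of degree up to $2m+10$, over any number field. In particular, an orthogonal cuspidal representation of $\GL_N$ has infinitely many $\PGL_2$-twists with non-zero central value if $N\le 13$, or if $N=14$ and its central character is trivial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $\K$ be a number field with adele ring $\A$. The reduction principle of Gourevitch, Gustafsson, Kleinschmidt, Persson and Sahi \cite{GGKPS} expands a cusp form in Fourier coefficients attached to $\K$-distinguished nilpotent orbits. It does not say which terms of the expansion are present, or which automorphic forms on their stabilizers the coefficients contain. For classical groups these are arithmetic questions, because Bessel periods are governed by central values of Rankin--Selberg $L$-functions. The larger the orbit, the smaller the family of twists, and the harder the non-vanishing problem.

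In this paper we show that the tools of the reduction principle can prove such non-vanishing, once they are made to keep track of $p$-adic frequencies. Call a cuspidal representation $\Pi$ of $\GL_N(\A)$ \emph{orthogonal} if it is unitary and $L(s,\Pi,\Sym^2)$ has a pole at $s=1$. If $\sigma$ is a globally generic cuspidal representation of the split group $\SO_{m+1}(\A)$, with $m$ even, then $L(s,\Pi\times\sigma)$ is the completed Rankin--Selberg $L$-function of $\Pi$ and the lift \cite{CKPS} of $\sigma$ to $\GL_m$.

\begin{maintheorem}[see \S\ref{ss:pfA}]\label{thm:A}
Let $m\ge2$ be even. Let $\Pi_1,\dots,\Pi_e$ be distinct orthogonal cuspidal representations of general linear groups over $\K$. Let $N$ be the sum of their degrees and $\omega$ the product of their central characters. Assume that
\begin{enumerate}
\item[(i)] $N\le 2m+8$, or
\item[(ii)] $N=2m+9$ and $\omega$ is not one of the $\Pi_i$, or
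\item[(iii)] $N=2m+10$ and $\omega=1$.
\end{enumerate}
Then there are infinitely many globally generic cuspidal representations $\sigma$ of $\SO_{m+1}(\A)$ such that
\[
L(\tfrac12,\Pi_1\times\sigma)\cdots L(\tfrac12,\Pi_e\times\sigma)\neq0 .
\]
\end{maintheorem}

Nothing is assumed about the local components of the $\Pi_i$. Since $\SO_3=\PGL_2$, the case $m=2$ gives the following.

\begin{maincor}\label{cor:B}
Let $\Pi$ be an orthogonal cuspidal representation of $\GL_N(\A)$. Assume that $N\le13$, or that $N=14$ and $\Pi$ has trivial central character. Then $L(\frac12,\Pi\times\sigma)\ne0$ for infinitely many cuspidal representations $\sigma$ of $\PGL_2(\A)$.
\end{maincor}

Theorem \ref{thm:A} follows from a statement about Fourier coefficients.

\begin{maintheorem}[see \S\ref{ss:pfC}]\label{thm:C}
Let $n\ge6$, and let $m$ be the largest even integer with $m\le n-4$. Let $\pi$ be a globally generic cuspidal representation of the split group $\SO_{2n}(\A)$. For every place $v$ in a set of positive density, there is a globally generic cuspidal representation $\sigma$ of $\SO_{m+1}(\A)$, supercuspidal at $v$, such that a Bessel period is non-zero on $\pi\otimes\sigma$.
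\end{maintheorem}

The proof of Theorem \ref{thm:C} uses neither a trace formula nor an unramified computation. To pass to Theorem \ref{thm:A} we quote automorphic descent \cite{GRS} and one direction of the Gan--Gross--Prasad conjecture \cite{JZ1}. The latter is established within the framework of Arthur's classification.

\subsection{The reflection principle}
We sketch the argument. A cusp form has \emph{type} $\xi$ if a deep congruence subgroup at $v$ acts on it by the character attached to $\xi\in\fg(\F)$, where $\F$ is the residue field. Roughly, the \emph{frequencies} of a Fourier coefficient are the types on which it is non-zero. Root exchange moves frequencies in a controlled way.

We use a coefficient $\cF^\flat$ whose expansion begins with terms for the partition $(2n-m-1,m+1)$ and ends with Whittaker coefficients. The terms are told apart by a polynomial $\beta(u;\xi)$ that root exchange does not change. It is linear on the Whittaker terms. On the first terms it is, up to a constant, the characteristic polynomial of the induced frequency on $\SO_{m+1}$.

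Since $\pi$ is generic, $\cF^\flat$ has many frequencies with $\beta$ linear. But $\cF^\flat$ also has a symmetry that does not respect its expansion. For even $n$ this is the functional equation of Eisenstein series on $\SL_2$. For odd $n$ it comes from unfolding an $\SL_2$-period in two opposite directions. We find a frequency with $\beta$ linear whose mirror image has $\beta(u)/u$ irreducible of degree $m$. Only the first terms can account for the mirror image, and they must do so through representations that are supercuspidal at $v$.

The method gives no control on $\sigma$ away from $v$, and it does not reach $N>2m+10$.

\subsection{Related works}
Which orbits below the maximal ones carry non-zero coefficients is one of the open questions listed in \cite{GGS}. The idea of deducing non-vanishing of twists from non-vanishing of Fourier coefficients is due to Ginzburg, Jiang and Rallis \cite{GJR}. Jiang and Zhang \cite{JZ2} carried it out for character twists on unitary groups in at most four variables, and made higher rank conditional on a conjecture about Fourier coefficients. Moment methods give non-vanishing $\GL_2$-twists for Maass forms on $\GL_3$ and $\GL_4$ over $\mathbb Q$ \cite{Li,BLM}, and non-vanishing character twists up to degree four \cite{RY}. We know of no result in the literature that reaches the degrees in Corollary \ref{cor:B} or the range in Theorem \ref{thm:A}.

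Several of our tools are borrowed. Root exchange and the deformation of Whittaker pairs come from \cite{GRS,GGS,GGKPS}. The link between characters of congruence subgroups and Whittaker models goes back to Rodier \cite{Ro} and M\oe glin--Waldspurger \cite{MW1}, and Nelson and Venkatesh \cite{NV} apply localized vectors to periods. The integrals behind our two reflections are modeled on the exterior square integral of Jacquet--Shalika \cite{JS} and on Ginzburg's spin integral for $\mathrm{GSO}_{10}$ \cite{Gi}. Those integrals unfold to Whittaker coefficients alone. Ours do not, and we exploit the extra terms. The search for a reflection in degree $14$ was prompted by an analogy with the $E_8$ symmetry of five-dimensional $\mathrm{SU}(2)$ gauge theory with seven flavors \cite{Se}, which plays no part in the proofs.

\subsection{Structure of the paper}
In \S\ref{s:prel} we recall root exchange and define frequencies. In \S\ref{s:chain} we connect $\cF^\flat$ to the Whittaker coefficient and find its first frequencies. In \S\ref{s:refl} we prove the reflection principle. In \S\ref{s:app} we deduce the main results and give examples. Appendix \ref{s:geo} constructs the nilpotent element that we reflect.

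\section{Preliminaries on Fourier coefficients and frequencies}\label{s:prel}

Fix $n\ge 6$ and $m$ as in Theorem \ref{thm:C}. Let $V$ have basis $x_1,\dots,x_n,y_1,\dots,y_n$, with the symmetric form for which
\[
\langle x_j,y_{n+1-j}\rangle=(-1)^j
\]
and all other pairings of basis vectors vanish. Put $G=\SO(V)$. We identify $\fg$ with $\wedge^2V$ by $(a\wedge b)c=\langle b,c\rangle a-\langle a,c\rangle b$, and with $\fg^*$ by $(X,Y)=\frac12\tr XY$. Thus $(X,a\wedge b)=\langle Xa,b\rangle$. For semisimple $S\in\fg$ with rational eigenvalues, $\fg^S_{\ge\lambda}$ is the sum of the eigenspaces of $\operatorname{ad}S$ with eigenvalue at least $\lambda$.

We take a cuspidal representation $\pi$ to consist of smooth vectors, so that it is stable under right translation by $G(\A)$. Rapid decay will be used in the following form. If $x$ is a fixed non-zero rational vector in $V$ or $\wedge^2V$, then
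\begin{equation}\label{e:decay}
|\eta(g)|\ll_{\eta,A}\|g^{-1}x\|_\A^{A}\qquad\text{for all }\eta\in\pi,\ A>0 .
\end{equation}

\subsection{Root exchange}
Fix a non-trivial character $\psi$ of $\A/\K$. Let $\fr$ be the Lie algebra of a unipotent $\K$-subgroup $R$, and let $f\in\fg$ vanish on $[\fr,\fr]$. With $[R]=R(\K)\backslash R(\A)$, put
\[
\cF_{\fr,f}[\eta](g)=\int_{[R]}\eta(ug)\,\psi((f,\log u))^{-1}du .
\]

\begin{defn}
An \emph{exchange datum} $(\fri,\fx,\fy,f)$ consists of the Lie algebra $\fa=\fri\oplus\fx\oplus\fy$ of a unipotent $\K$-subgroup, with $[\fa,\fa]\subset\fri$, and an element $f\in\fg$ that vanishes on $\fx\oplus\fy$. We require that the form $\omega_f(X,Y)=(f,[X,Y])$ on $\fa$ have radical $\fri$, and that $\fx$ and $\fy$ be isotropic.
\end{defn}

\begin{lemma}[{cf.\ \cite[\S7.1]{GRS}, \cite[\S3.1]{GGKPS}}]\label{l:exch}
For an exchange datum we have
\begin{equation}\label{e:exch}
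\cF_{\fri+\fx,f}[\eta](g)=\int_{\fx(\A)}\cF_{\fri+\fy,f}[\eta](e^Xg)\,dX ,
\end{equation}
and likewise with $\fx$ and $\fy$ interchanged. For $X\in\fx(\A)$ and $Y\in\fy(\A)$,
\begin{equation}\label{e:comm}
\cF_{\fri+\fy,f}[\eta](e^Xe^Yg)=\psi(\omega_f(X,Y))\,\cF_{\fri+\fy,f}[\eta](e^Xg).
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{e:comm} holds because $(f,\Ad(e^X)Y)=\omega_f(X,Y)$. It shows that the integrand in \eqref{e:exch} has bounded support in the finite part of $X$. Differentiating in $Y$ shows that it decays rapidly in the archimedean part. The Fourier expansion of $\cF_{\fri,f}[\eta]$ along $\fy$ is $\sum_{X\in\fx(\K)}\cF_{\fri+\fy,f}[\eta](e^Xg)$. Integrating it over $\fx(\A)/\fx(\K)$ gives \eqref{e:exch}.
\end{proof}

\subsection{Frequencies}
Let $v$ be a finite place with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We always discard finitely many $v$. So we may assume that $v$ is unramified over $\mathbb Q$, that the characteristic of $\F$ is large in terms of $n$, and that $\psi_v$ has conductor $\cO$. For $r\ge1$ put $G_r=\exp(\varpi^r\fg(\cO))$. An element $\xi\in\fg(\F)$ defines a character of $G_r/G_{r+1}$ by
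\[
\chi_\xi(e^X)=\psi_v\bigl(\varpi^{-r-1}(\xi,X)\bigr).
\]
The integer $r$ will be fixed in \S\ref{ss:Whit}. We say that $\eta\in\pi$ has \emph{type} $\xi$ if $G_r$ acts on it by $\chi_\xi$. Translation by $k\in G(\cO)$ changes the type to $\Ad(k)\xi$. Translation by $G_1$, or by the adeles $G(\A^v)$ away from $v$, preserves it.

\begin{lemma}\label{l:supp}
Let $R$ be a unipotent $\K_v$-subgroup with Lie algebra $\fr$, and let $f\in\fg(\K_v)$. Let $\Lambda$ be a linear functional on $\pi$ with $\Lambda\circ\pi(e^X)=\psi_v((f,X))\Lambda$ for all $X\in\fr$. Suppose that $\eta$ has type $\xi$ and that $\Lambda(\pi(g)\eta)\ne0$ for some $g\in G(\A)$. Then $\xi$ has a lift $\tilde\xi\in\fg(\cO)$ such that
\[
\varpi^{-r-1}\Ad(g_v)\tilde\xi\in f+\fr^\perp .
\]
\end{lemma}

\begin{proof}
Take any lift $\tilde\xi$, and put $L=\Ad(g_v)\varpi^r\fg(\cO)$. Comparing the two equivariance properties shows that the linear form $f-\varpi^{-r-1}\Ad(g_v)\tilde\xi$ maps $\fr\cap L$ into $\cO$. As $\fr\cap L$ is a direct summand of $L$, this map extends to an element of the dual lattice $\varpi^{-r}\Ad(g_v)\fg(\cO)$. Correct $\tilde\xi$ accordingly.
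\end{proof}

\begin{defn}
Fix a diagonal element $d\in G(\K_v)$. We say that $\xi\in\fg(\F)$ is a \emph{frequency} of $\cF_{\fr,f}$ if $\cF_{\fr,f}[\eta](d)\ne0$ for some $\eta\in\pi$ of type $\xi$.
\end{defn}

It is equivalent to ask for non-vanishing somewhere on $d\,G_1G(\A^v)$.

\begin{lemma}\label{l:freq}
Assume that $\Ad(d)$ preserves each of the subspaces named below.
\begin{enumerate}
\item[(i)] The set of frequencies of $\cF_{\fr,f}$ is stable under $R(\F)$.
\item[(ii)] If $\fr$ is an ideal in $\fr'$, then every frequency of $\cF_{\fr',f}$ is a frequency of $\cF_{\fr,f}$.
\item[(iii)] Let $(\fri,\fx,\fy,f)$ be an exchange datum such that $\omega_f$ pairs $\fx(\cO)$ and $\fy(\cO)$ perfectly and $\Ad(d)^{-1}f=\varpi^{-r-1}f$. A frequency of $\cF_{\fri+\fx,f}$ that vanishes on $\fy(\F)$ is a frequency of $\cF_{\fri+\fy,f}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from left equivariance under $dR(\cO)d^{-1}$.

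In (ii), the function $\cF_{\fr,f}[\eta]$ is non-zero somewhere on $R'(\A)d$. It is left $R'(\K)$-invariant, and $R'(\K)R'(\A^v)$ is dense in $R'(\A)$.

In (iii), equation \eqref{e:exch} gives $X\in\fx(\A)$ with $\cF_{\fri+\fy,f}[\eta](e^Xd)\neq0$. Put $X'=\Ad(d)^{-1}X_v$. The vector $\eta$ is fixed by $\exp(\varpi^r\fy(\cO))$, so \eqref{e:comm} gives $\varpi^{-1}\omega_f(X',\fy(\cO))\subset\cO$. Hence $X'\in\varpi\fx(\cO)$, and $e^Xd\in d\,G_1G(\A^v)$.
\end{proof}

We apply (iii) to finitely many exchange data, which depend only on $n$. The pairings are therefore perfect for almost all $v$.

\section{Relating different Fourier coefficients}\label{s:chain}

\subsection{A chain of coefficients}\label{ss:chain}
Let $f\in\fg$ be the nilpotent element with $fx_j=x_{j+1}$ and $fy_j=y_{j+1}$, where $x_{n+1}=y_{n+1}=0$. Define $S_t\in\fg$ by
\[
S_tx_j=(n+1-2j+t)x_j,\qquad S_ty_j=(n+1-2j-t)y_j .
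\]
Then $[S_t,f]=-2f$. For $0\le i\le n-1$ put $\fr_i=\fg^{S_i}_{\ge2}$. The eigenvalues of $\operatorname{ad}S_i$ are even, so $\fr_i^\perp=\fg^{S_i}_{\ge0}$. The coefficient $\cF_{\fr_0,f}$ is the neutral one for the partition $(n,n)$, and $\fr_{n-1}$ is the nilradical of a Borel subalgebra.

Let $0\le i\le n-2$. In passing from $\fr_i$ to $\fr_{i+1}$ one gains the first of the spaces
\[
\fn_i=\operatorname{Span}\{x_a\wedge x_b:a+b=n+1+i\},\qquad
\fy_i=\operatorname{Span}\{y_a\wedge y_b:a+b=n-i\}
\]
and loses the second. Their dimensions are $\lfloor\frac{n-i}2\rfloor$ and $\lfloor\frac{n-i-1}2\rfloor$, and their sum is the $1$-eigenspace of $S_{i+1/2}$. By $\sll_2$-theory, the pairing $\omega_f$ between them has no kernel in $\fy_i$. Its kernel $\fz_i\subset\fn_i$ is zero if $n-i$ is odd. If $n-i$ is even, it is spanned by
\[
z_i=\sum_{a+b=n+1+i}(-1)^a\,x_a\wedge x_b .
\]
In the even case choose $f_i\in\operatorname{Span}\{y_a\wedge y_b:a+b=n+1-i\}$ with $(f_i,z_i)=1$. In the odd case put $f_i=0$. Let $\fx_i$ be the kernel of $f_i$ on $\fn_i$. For every $a\in\K$,
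\begin{equation}\label{e:datum}
\bigl((\fr_i\cap\fr_{i+1})\oplus\fz_i,\ \fx_i,\ \fy_i,\ f+af_i\bigr)
\end{equation}
is an exchange datum with total space $\fg^{S_{i+1/2}}_{\ge1}$. It relates $\fr_i\oplus\fz_i$ to $\fr_{i+1}$. The total space annihilates $x_1$, since $x_1$ has the largest eigenvalue.

\subsection{A polynomial invariant}
For $\zeta\in\fg$, over any of our fields, and for an isotropic vector $x$, put
\[
\beta_x(u;\zeta)=\det(u-\zeta)\,\langle(u-\zeta)^{-1}x,x\rangle,\qquad \beta=\beta_{x_1}.
\]
This is a polynomial in $u$. Conjugating $\zeta$ by an element that fixes $x_1$ does not change $\beta$. If the element only preserves the line through $x_1$, then $\beta$ is multiplied by a non-zero constant.

\begin{lemma}\label{l:deg}
Let $n-i$ be even and $\zeta\in f+af_i+\fr_{i+1}^\perp$. Then
\[
\beta(u;\zeta)=\pm a\,u^{n-1-i}+\text{terms of lower degree},
\]
with a sign that depends only on $n$ and $i$.
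\end{lemma}

\begin{proof}
Use the grading by $S_{i+1}$. The vector $x_1$ has weight $n+i$, and the only negative component of $\zeta$ is $f+af_i$, of weight $-2$. Hence $\langle\zeta^jx_1,x_1\rangle=0$ for $j<n+i$. Since $f_i$ maps the $x$'s to the $y$'s and kills the $y$'s,
\[
\langle\zeta^{n+i}x_1,x_1\rangle=a\sum_{b+c=n+i-1}\langle f^bf_if^cx_1,x_1\rangle=\pm a\,(f_i,z_i).\qedhere
\]
\end{proof}

\subsection{The coefficient $\cF^\flat$}\label{ss:flat}
Put $k=2\lfloor n/2\rfloor$ and $i_0=n-m-3$.
\begin{itemize}
\item If $n$ is even, then $i_0=1$. Put $x^\flat_j=x_j$, $y^\flat_j=y_j$ and $x^*=y_1$.
\item If $n$ is odd, then $i_0=2$. Put $x_j^\flat=x_{j+1}$, $y^\flat_j=-y_j$ and $x^*=-y_n$.
\end{itemize}
The vectors $x^\flat_j,y^\flat_j$ with $1\le j\le k$ span a space $V^\flat$ of the same shape as $V$, with $k$ in place of $n$. We mark by $\flat$ the objects of \S\ref{ss:chain} attached to it. For odd $n$, its orthogonal complement is spanned by $x_1$ and $x^*$, with $\langle x_1,x^*\rangle=1$.

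Since $k$ is even, $V^\flat$ is the tensor product of symplectic spaces $\K^k$ and $\K^2$. The group $H=\SL_2$ acts on the second factor, that is, on every plane $\operatorname{Span}(x_j^\flat,y_j^\flat)$ in the same way. It commutes with $S_0^\flat$ and $f^\flat$. Its upper unipotent subgroup $N_H$ has Lie algebra $\fz_0^\flat$.

Let $\fm=0$ for even $n$, and $\fm=x_1\wedge V^\flat$ for odd $n$. We define
\[
\fr^\flat=\fr_0^\flat\oplus\fz_0^\flat\oplus\fm,\qquad \cF^\flat=\cF_{\fr^\flat,f}.
\]
Comparing eigenvalues gives $\fr_{i_0}=\fr_1^\flat\oplus\fm$. Take the datum \eqref{e:datum} for $V^\flat$ with $i=0$ and $a=0$, add $\fm$ to its first entry, and replace $f^\flat$ by $f$. The result is again an exchange datum. Indeed, for odd $n$ we have $(f,x_1\wedge w)=\langle x_1^\flat,w\rangle$, and the total space of the original datum annihilates $x_1^\flat$. Thus $\cF^\flat$ and $\cF_{\fr_{i_0},f}$ are related by one root exchange, inside the stabilizer of $x_1$.

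\subsection{Frequencies coming from the Whittaker coefficient}\label{ss:Whit}
From now on $\pi$ is globally generic. After conjugating by a rational diagonal element, we may assume that $\mathcal W=\cF_{\fr_{n-1},f_W}$ is non-zero on $\pi$, where $f_W=f+a_0f_{n-2}$ and $a_0\in\K^\times$. Choose $\eta_0\in\pi$ with $\mathcal W[\eta_0](1)\neq0$.

Let $v$ be a place at which $a_0$ is a unit. Fix an odd $r$ such that $G_r$ fixes $\eta_0$, and put
\[
d=\varpi^{-\frac{r+1}2S_{n-1}} .
\]
Then $\Ad(d)^{-1}$ multiplies $f$, $f^\flat$ and $f_W$ by $\varpi^{-r-1}$, and it preserves all the subspaces introduced above. We can write $d=t_0d_0$, where $t_0\in H(\K_v)$ and $d_0\in G(\K_v)$ are diagonal and $d_0$ commutes with $H$.

\begin{prop}\label{p:plus}
There is $c\in\F^\times$ such that every nilpotent $\xi\in f+(\fr^\flat)^\perp$ over $\F$ with $\beta(u;\xi)=cu$ is a frequency of $\cF^\flat$.
\end{prop}

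\begin{proof}
Let $U=\exp\fr_{n-1}$, and let $\bar B$ be the opposite Borel subgroup. We have $G_r=(U\cap G_r)(\bar B\cap G_r)$. The second factor fixes $\pi(d)^{-1}\eta_0$, and $\chi_{f_W}$ is trivial on it. So the projection $\eta$ of $\pi(d)^{-1}\eta_0$ to the vectors of type $f_W$ is a twisted average over $U\cap G_r$. It satisfies $\mathcal W[\eta](d)=\mathcal W[\eta_0](1)$, so $f_W$ is a frequency of $\mathcal W$. By Kostant's slice theorem \cite{Ko}, which holds in large characteristic, the nilpotent elements of $f_W+\fr_{n-1}^\perp$ over $\F$ form one $U(\F)$-orbit. By Lemma \ref{l:freq}(i), all of them are frequencies of $\mathcal W$.

Let $c=\pm a_0$, with the sign of Lemma \ref{l:deg} for $i=n-2$, and let $\xi$ be as in the statement. We move $\xi$ along the chain $\fr^\flat,\fr_{i_0},\dots,\fr_{n-1}$. At each step we conjugate $\xi$ by the element of $\exp\fy(\F)$ that makes it vanish on $\fx(\F)$, where $\fx$ and $\fy$ belong to the exchange datum of that step. The conjugate still vanishes on $\fy(\F)$ and has the same $\beta$. After the step that starts at $\fr_i$, it lies in $f+af_i+\fr_{i+1}^\perp$ for some $a\in\F$. By Lemma \ref{l:deg}, we have $af_i=0$ if $i<n-2$, and $a=a_0$ if $i=n-2$.

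The last conjugate is therefore a frequency of $\mathcal W$. Now go back along the chain, applying parts (iii), (ii) and (i) of Lemma \ref{l:freq} at each step.
\end{proof}

\section{The reflection principle}\label{s:refl}

\subsection{Statement}
For odd $n$, let $V^\flat_j$ be the $j$-eigenspace of $S_0^\flat$ on $V^\flat$. It is a plane for each odd $j$ with $|j|\le n-2$. The following lemma is proved in Appendix \ref{s:geo}.

\begin{lemma}\label{l:geo}
For every $v$ in a set of positive density and every $c\in\F^\times$, there is a nilpotent $\xi\in f+(\fr^\flat)^\perp$ over $\F$ with the following properties.
\begin{enumerate}
\item[(i)] $\beta_{x_1}(u;\xi)=cu$, and $\beta_{x^*}(u;\xi)/u$ is an irreducible polynomial of degree $m$.
\item[(ii)] If $n$ is even, then $(\xi,X)=\frac12\tr(\diag(1,-1)X)$ for $X\in\sll_2(\F)$.
\item[(iii)] If $n$ is odd, then $\xi$ vanishes on $\sll_2(\F)$ and on $x^*\wedge V_j^\flat$ for all $j>2-n$.
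\end{enumerate}
\end{lemma}

Fix such a place $v$. Let $\cS$ be the group of all $g\in G(\A)$ such that $g_v$ preserves the line $\K_vx_1$. Call $\xi\in\fg(\F)$ \emph{elliptic} if $\beta(u;\xi)/u$ is irreducible of degree $m$.

For odd $n$, let $\epsilon\in\mathrm O(V)(\K)$ interchange $x_1$ and $x^*$ and fix $V^\flat$ pointwise. For even $n$, let $\epsilon=1$. Put $\eta^\epsilon(g)=\eta(\epsilon g\epsilon)$ and $\pi^\epsilon=\{\eta^\epsilon:\eta\in\pi\}$.

\begin{prop}\label{p:refl}
There is a vector $\eta\in\pi^\epsilon$ of elliptic type such that $\cF^\flat[\eta]$ does not vanish identically on $\cS$.
\end{prop}

For the proof, take $c$ from Proposition \ref{p:plus} and $\xi$ from Lemma \ref{l:geo}. We obtain $\eta\in\pi$ of type $\xi$ with
\begin{equation}\label{e:start}
\cF^\flat[\eta](t_0d_0)\ne0 .
\end{equation}
In both cases below we move $x^*$ into the position of $x_1$.

\subsection{Proof for even $n$}
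Put $\Phi(h)=\cF_{\fr_0,f}[\eta](hd_0)$ for $h\in H(\A)$. This function is left $H(\K)$-invariant. It decays rapidly by \eqref{e:decay} with $x=x_1$. The group $H(\K_v)\cap G_r$ acts on it by $\chi_\xi$. Its constant term along $N_H$ is $\Phi_0(h)=\cF^\flat[\eta](hd_0)$.

Write $t(a)=\diag(a,a^{-1})$. For a Hecke quasi-character $\nu$ with exponent greater than $1$, the integral
\[
\Phi_\nu(h)=\int_{\A^\times/\K^\times}\Phi_0(t(a)h)\,\nu(a)|a|^{-1}d^\times a
\]
converges absolutely. By \eqref{e:start} and Mellin inversion, $\Phi_\nu(1)\ne0$ for some $\nu$. This forces
\begin{equation}\label{e:nu}
\nu_v(a)=\chi_\xi(t(a))^{-1}\qquad\text{for }a\in1+\varpi^r\cO .
\end{equation}

By unfolding, $\Phi_\nu\ne0$ exactly when $\Phi$ pairs non-trivially with an Eisenstein series induced from $\nu$. These pairings are meromorphic in $\nu$, and the functional equation relates the series for $\nu$ to those for $\nu^{-1}$ \cite[Chapter IV]{MW2}. Hence $\Phi_{\nu'}\neq0$ for some $\nu'=\nu^{-1}|\cdot|^s$ with $\operatorname{Re}s$ large.

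Choose $h$ with $\Phi_{\nu'}(h)\ne0$ and $h_v\in H(\cO)$. Compare the left and right equivariance of $\Phi_{\nu'}$ under the upper triangular elements of $H(\K_v)\cap G_r$. By \eqref{e:nu} and Lemma \ref{l:geo}(ii), the comparison gives
\[
h_v\begin{pmatrix}1&0\\0&-1\end{pmatrix}h_v^{-1}\equiv\begin{pmatrix}-1&*\\0&1\end{pmatrix}\pmod\varpi .
\]
So $h_v^{-1}x_1$ reduces to a non-zero multiple of $x^*$. The vector $\pi(h)\eta$ has type $\Ad(h_v)\xi$, which is elliptic by Lemma \ref{l:geo}(i). Finally, $\cF^\flat[\pi(h)\eta](t(a)d_0)=\Phi_0(t(a)h)$ is non-zero for some $a$, and $t(a)d_0\in\cS$. \qed

\subsection{Proof for odd $n$}
For odd $t$ with $|t|\le n-2$, put
\[
\fq_t=\fr_0^\flat\oplus\bigoplus_{j>1-t}x_1\wedge V_j^\flat\oplus\bigoplus_{j>1+t}x^*\wedge V_j^\flat,
\qquad
\cP_t[\eta](g)=\int_{[H]}\cF_{\fq_t,f^\flat}[\eta](hg)\,dh .
\]
The group $H$ normalizes $\fq_t$ and fixes $f^\flat$. Since $\fq_t$ annihilates the plane $V^\flat_{n-2}$, the integral converges by \eqref{e:decay} with $x=x_1^\flat$. We speak of frequencies of $\cP_t$ with $d_0$ in place of $d$.

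\emph{Step 1: unfolding.} Expand $\cF_{\fq_{n-2},f^\flat}[\eta]$ along $x_1\wedge V^\flat_{2-n}$, which is the part of $\fm$ missing from $\fq_{n-2}$. The characters are indexed by $V^\flat_{n-2}(\K)$. The zero term vanishes by cuspidality, because $\fm$ is the nilradical of a parabolic subalgebra. The other characters form the $H(\K)$-orbit of $x_1^\flat$, whose stabilizer is $N_H(\K)$. Hence, for every cusp form $\eta$,
\begin{equation}\label{e:unfold}
\cP_{n-2}[\eta](g)=\int_{N_H(\A)\backslash H(\A)}\cF^\flat[\eta](hg)\,dh .
\end{equation}
The convergence is absolute. Indeed, for $h$ in a Siegel set, the sum of the absolute values of the Fourier terms is bounded by finitely many derivatives of $\eta$, times a power of $\|h\|$. These derivatives decay rapidly by \eqref{e:decay} with $x=x_1\wedge x_1^\flat$, a vector annihilated by $\fr^\flat$.

\emph{Step 2: $\xi$ is a frequency of $\cP_{n-2}$.} The element $d_0$ acts on $x_1\wedge V^\flat_{2-n}$ by a scalar $b\in\K_v^\times\subset\A^\times$. For $w\in V^\flat_{2-n}(\A)$,
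\begin{equation}\label{e:w}
\cF^\flat[\eta](hd_0e^{x_1\wedge w})=\psi(\langle bh^{-1}x_1^\flat,w\rangle)\,\cF^\flat[\eta](hd_0).
\end{equation}
The map $h\mapsto bh^{-1}x_1^\flat$ is continuous and injective on $N_H(\A)\backslash H(\A)$. So by \eqref{e:unfold}, the function $w\mapsto\cP_{n-2}[\eta](d_0e^{x_1\wedge w})$ is the Fourier transform of a finite measure on $V_{n-2}^\flat(\A)$. By \eqref{e:start} this measure is non-zero. Hence the function is non-zero at some $w$.

It remains to see that $w_v\in\varpi V^\flat_{2-n}(\cO)$. Apply \eqref{e:w} to vectors in $\varpi^rV^\flat_{2-n}(\cO)$, and recall that $\xi$ agrees with $f$ on $\fm$. We find that $\cF^\flat[\eta](hd_0)\neq0$ implies
\[
\varpi^{r+1}bh_v^{-1}x_1^\flat\equiv x_1^\flat\pmod\varpi .
\]
By Lemma \ref{l:geo}(iii), the function $h\mapsto\cF^\flat[\eta](hd_0)$ is right invariant under $H(\K_v)\cap G_r$. On its support, this group moves $bh_v^{-1}x_1^\flat$ uniformly through a coset of $\varpi^{-1}V^\flat_{n-2}(\cO)$. The measure is thus invariant under translation by this lattice, and the claim follows.

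\emph{Step 3: from $\cP_{n-2}$ to $\cP_{2-n}$.} Let $t$ be even with $|t|\le n-3$. Put
\[
\fri=\fq_{t+1}\cap\fq_{t-1},\qquad\fx=x_1\wedge V^\flat_{1-t},\qquad\fy=x^*\wedge V^\flat_{1+t}.
\]
Then $\fq_{t+1}=\fri\oplus\fx$ and $\fq_{t-1}=\fri\oplus\fy$. Since $f^\flat:V^\flat_{t+1}\to V^\flat_{t-1}$ is bijective, $(\fri,\fx,\fy,f^\flat)$ is an exchange datum. The group $H$ preserves it, and preserves the Haar measure on $\fx(\A)$. Integrating \eqref{e:exch} over $[H]$ gives
\[
\cP_{t+1}[\eta](g)=\int_{\fx(\A)}\cP_{t-1}[\eta](e^Xg)\,dX .
\]
To justify the change of order, note that $g\mapsto\cF_{\fq_{t-1},f^\flat}[\eta](hg)$ satisfies \eqref{e:comm} for every $h\in H(\A)$. This gives decay in $X$, at the cost of differentiating $\eta$. The decay in $h$ is uniform in $X$, because $\fx$ annihilates $V^\flat_{n-2}$.

Thus \eqref{e:exch} and \eqref{e:comm} hold for $\cP_{t\pm1}$. Also $\Ad(d_0)^{-1}f^\flat=\varpi^{-r-1}f^\flat$, and $\xi$ vanishes on $\fy(\F)$ by Lemma \ref{l:geo}(iii). The proof of Lemma \ref{l:freq}(iii) therefore applies. By descending induction, $\xi$ is a frequency of $\cP_{2-n}$.

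\emph{Step 4: reflection.} Let $\eta'\in\pi$ have type $\xi$ and satisfy $\cP_{2-n}[\eta'](d_0)\neq0$. Conjugation by $\epsilon$ interchanges $\fq_t$ and $\fq_{-t}$ and fixes $H$ and $f^\flat$. So $\cP_{n-2}[\eta'^\epsilon](\epsilon d_0\epsilon)\ne0$. By \eqref{e:unfold}, $\cF^\flat[\eta'^\epsilon]$ is non-zero at a point of $H(\A)\epsilon d_0\epsilon\subset\cS$. The type of $\eta'^\epsilon$ is $\Ad(\epsilon)\xi$, which is elliptic by Lemma \ref{l:geo}(i). \qed

\section{Applications and examples}\label{s:app}

\subsection{Proof of Theorem \ref{thm:C}}\label{ss:pfC}
Conjugation by $\epsilon$ carries Bessel periods to Bessel periods, so it is enough to treat $\pi^\epsilon$. Let $\eta\in\pi^\epsilon$ be given by Proposition \ref{p:refl}, and let $\xi$ now denote its elliptic type.

Let $g\in\cS$, let $\tilde\xi$ be any lift of $\xi$, and put $\zeta=\varpi^{-r-1}\Ad(g_v)\tilde\xi$. Up to rescaling the variable and multiplying by a constant, $\beta(u;\zeta)$ equals $\beta(u;\tilde\xi)$. The latter is an odd polynomial over $\cO$ that reduces to $\beta(u;\xi)$. Therefore
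\begin{equation}\label{e:ell}
\begin{gathered}
\deg\beta(u;\zeta)\ge m+1,\\
\text{and if equality holds, then $\beta(u;\zeta)/u$ is irreducible over $\K_v$.}
\end{gathered}
\end{equation}

\emph{Step 1: the first terms of the expansion occur.} Put $i=i_0+1=n-m-2$. Then $\fz_{i_0}=0$ and $\fz_i\ne0$. All our root exchanges take place in the stabilizer of $x_1$, so they preserve non-vanishing on $\cS$. Hence $\cF_{\fr_i,f}[\eta]$ is non-zero on $\cS$. Expand it along $\fz_i$ and apply \eqref{e:datum}. We find $a\in\K$ such that $\cF_{\fr_{i+1},\phi}[\eta]$ is non-zero on $\cS$, where $\phi=f+af_i$. Lemmas \ref{l:supp} and \ref{l:deg}, together with \eqref{e:ell}, show that $a\ne0$.

\emph{Step 2: passage to a Bessel coefficient.} Grade $V$ by $S_{i+1}$. All weights are even, and $x_1$ has the top weight $2\ell=n+i$. By the proof of Lemma \ref{l:deg}, $\langle\phi^{2\ell}x_1,x_1\rangle\ne0$. So the vectors $e_j=\phi^jx_1$, for $0\le j\le2\ell$, span a non-degenerate $\phi$-stable space $V'$.

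Its orthogonal complement $W$ has the weights $m,m-2,\dots,-m$, each once. Thus $\SO(W)$ is the split group $\SO_{m+1}$. Since $\phi\in f+\fg^{S_0}_{\ge0}$, the kernel of $\phi$ has dimension at most two. So $\phi|_W$ is a regular nilpotent element.

For $0\le t\le1$ put
\[
\fb_t=\so(V')_{>0}\oplus\so(W)_{>0}\oplus\bigoplus_{j+tj'>1}V'_j\wedge W_{j'},
\]
where subscripts denote weights. Then $\fb_1=\fr_{i+1}$, and $\fb_0=\fn_B\oplus\so(W)_{>0}$ with
\[
\fn_B=\so(V')_{>0}\oplus(V'_{>0}\wedge W).
\]
The pair $(\fn_B,\phi|_{V'})$ defines a Bessel coefficient with stabilizer $\SO(W)$.

The algebra $\fb_t$ jumps at finitely many $t$, all in $(0,1)$. At such a $t$, let $\fx$ and $\fy$ be the sums of the spaces $V'_j\wedge W_{j'}$ on the line $j+tj'=1$, with $j'>0$ and $j'<0$ respectively. A bracket of two such spaces has its $\so(W)$-component in weight $2/t>2$, where $\phi$ vanishes. Its $\so(V')$-component has weight $2$. It pairs the index $(j,j')$ perfectly with $(2-j,-j')$, and this index occurs because $|j-1|<m<2\ell$. So $(\fb_t,\fx,\fy,\phi)$ is an exchange datum, and its total space annihilates $x_1$.

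We conclude that $\cF_{\fb_0,\phi}[\eta](g)\ne0$ for some $g\in\cS$. In other words, the automorphic function
\[
D(h)=\cF_{\fn_B,\phi}[\eta](hg),\qquad h\in\SO(W)(\A),
\]
has a non-zero Whittaker coefficient.

\emph{Step 3: cuspidality.} Let $Q$ be a proper parabolic subgroup of $\SO(W)$ over $\K_v$, with unipotent radical $U_Q$. Let $\Lambda$ be a functional on $\pi^\epsilon$ that is $U_Q(\K_v)$-invariant and transforms under $\exp\fn_B(\K_v)$ by the Bessel character. We claim that $\Lambda$ annihilates every translate of $\eta$ by $\cS$.

Otherwise Lemma \ref{l:supp} gives an element $\zeta$, satisfying \eqref{e:ell}, that agrees with $\phi$ on $\fn_B$ and vanishes on the Lie algebra of $U_Q$. The second condition says that the component $\zeta_W\in\so(W)$ of $\zeta$ preserves a non-zero isotropic subspace. So $\det(u-\zeta_W)/u$ is divisible by $q(u)q(-u)$ for a non-constant polynomial $q$, and is reducible.

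Up to a non-zero constant, $\beta(u;\zeta)$ is the minor of $u-\zeta$ obtained by deleting the row of $e_0$ and the column of $e_{2\ell}$. Order the remaining columns and rows as
\[
e_0,\dots,e_{\ell-1},W,e_\ell,\dots,e_{2\ell-1}\qquad\text{and}\qquad e_1,\dots,e_\ell,W,e_{\ell+1},\dots,e_{2\ell}.
\]
By the first condition the matrix is then block triangular. Its diagonal blocks are $u-\zeta_W$ and scalars $-1$. Hence $\beta(u;\zeta)$ is a non-zero multiple of $\det(u-\zeta_W)$. This contradicts \eqref{e:ell} and proves the claim.

Since $\SO(W)(\A)\subset\cS$, the claim shows that all constant terms of $D$ vanish. The function $D$ and its derivatives are bounded, so $D$ is a smooth vector in the cuspidal $L^2$-space. Its expansion into irreducible components converges uniformly on compact sets. Hence its projection $D_\sigma$ to some irreducible cuspidal representation $\sigma$ has a non-zero Whittaker coefficient. Then $\sigma$ is globally generic and $\int D\,\overline{D_\sigma}\neq0$.

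Suppose that $\sigma_v$ is not supercuspidal. Then, for some $Q$, a $U_Q(\K_v)$-invariant functional on $\sigma$ is non-zero on a translate of $D_\sigma$. Composing it with the projection to $\sigma$ and with $\cF_{\fn_B,\phi}$ contradicts the claim. So $\bar\sigma$ has all the required properties. \qed

\subsection{Proof of Theorem \ref{thm:A}}\label{ss:pfA}
We use two published results.
\begin{enumerate}
\item[(a)] An isobaric sum of distinct orthogonal cuspidal representations, of total degree $2n\ge4$ and with trivial central character, is the weak lift of a globally generic cuspidal representation of the split group $\SO_{2n}(\A)$. This is the automorphic descent of Ginzburg, Rallis and Soudry \cite{GRS}.
\item[(b)] Let $\pi$ and $\sigma$ be cuspidal representations of $\SO(V)(\A)$ and $\SO(W)(\A)$ with generic Arthur parameters. If the Bessel period is non-zero on $\pi\otimes\sigma$, then the Rankin--Selberg $L$-function of their lifts is non-zero at $s=\frac12$ \cite[Theorem 5.7]{JZ1}; see also \cite{GJR}. Globally generic cuspidal representations have generic parameters by \cite{CKPS}.
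\end{enumerate}

We first add quadratic characters to the list $\Pi_1,\dots,\Pi_e$, keeping its members distinct, so that $\omega=1$ and $N\in\{2m+8,2m+10\}$.
\begin{itemize}
\item If $N\le2m+7$, add $2m+10-N\ge3$ new characters with product $\omega$.
\item If $N=2m+8$ and $\omega\ne1$, add a new pair $\chi,\chi\omega$.
\item If $N=2m+9$, add $\omega$.
\end{itemize}
Now $n=N/2$ equals $m+4$ or $m+5$. Apply Theorem \ref{thm:C} to the representation $\pi$ given by (a). For infinitely many $v$ we obtain a representation $\sigma$ that is supercuspidal at $v$, and by (b) the product $\prod_iL(s,\Pi_i\times\sigma)$ is non-zero at $s=\frac12$. Every factor is holomorphic there, so every factor is non-zero. A given $\sigma$ is ramified at only finitely many places, so infinitely many different $\sigma$ occur. \qed

\subsection{Examples}
In each of the following cases, the stated value is non-zero for infinitely many cuspidal representations $\sigma$ of $\PGL_2(\A)$.
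\begin{enumerate}
\item[(i)] $L(\frac12,\Sym^{2j}\tau\times\sigma)$ for $1\le j\le6$, where $\tau$ comes from a non-CM holomorphic newform over $\mathbb Q$ of weight at least two and trivial character. The symmetric powers are cuspidal by \cite{NT}. For $j=6$ this $L$-function has degree $26$.
\item[(ii)] $\prod_{i=1}^4L(\frac12,\Ad\tau_i\times\sigma)$, for four non-dihedral cuspidal representations $\tau_i$ of $\GL_2(\A)$. Here $\Ad\tau_i$ is the lift of \cite{GJ}.
\item[(iii)] $\prod_{i=1}^3L(\frac12,\tau_i\times\tau_i'\times\sigma)$, for three pairs of cuspidal representations of $\PGL_2(\A)$ whose products $\tau_i\boxtimes\tau_i'$ \cite{Ra} are cuspidal.
\end{enumerate}
In (ii) and (iii) the number field is arbitrary, and the representations may come from Maass forms.

\appendix
\section{Some geometric lemmas}\label{s:geo}

Put $l=n-1$. Let $q(u)=1$ for even $n$, and $q(u)=1-u^2$ for odd $n$.

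\begin{lemma}\label{l:poly}
For every $v$ in a set of positive density, there are $\rho_1,\dots,\rho_l\in\F$ and an even irreducible polynomial $p\in\F[u]$ of degree $m$ such that
\begin{equation}\label{e:poly}
\prod_{j=1}^l(u^2-\rho_j^2)=u^{2l}-q(u)p(u),\qquad\sum_{j=1}^l\rho_j=1 .
\end{equation}
\end{lemma}

\begin{proof}
We first solve \eqref{e:poly} over $\mathbb C$ with $p$ equal to a constant $\gamma=\tau^{2l}$. For $|u|\le\frac35$ we have $|q(u)^{1/2l}-1|\le\frac1{2l}$. By Rouch\'e's theorem, for $|\tau|\le\frac12$ the equation $u=\tau q(u)^{1/2l}$ has a unique solution $\rho(\tau)$ in this disc. The function $\rho$ is holomorphic, odd and injective, and $|\rho(\tau)-\tau|\le\frac1{4l}$.

For $\tau\ne0$, the numbers $\rho_j=\rho(e^{\pi ij/l}\tau)$ have distinct non-zero squares and satisfy the first equation. Their sum differs from $b\tau$ by at most $\frac14$, where $b=\sum_{j=1}^le^{\pi ij/l}$ and $|b|=1/\sin\frac\pi{2l}>3$. By Rouch\'e's theorem again, $\sum\rho_j-1$ has exactly one zero with $|\tau|<\frac12$. This zero is simple and is not $\tau=0$.

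So \eqref{e:poly}, viewed as $l+1$ equations in $(\rho_1,\dots,\rho_l,\gamma)$, has a solution with $\gamma\ne0$ and non-zero Jacobian. Being isolated, the solution is defined over a finite extension of $\K$. At almost every $v$ that splits completely in this extension, it reduces to a solution over $\F$ with the same two properties.

Choose an even irreducible $p_0\in\F[u]$ of degree $m$ with $p_0(0)=1$. For example, rescale the minimal polynomial of a square root of a multiplicative generator of the extension of $\F$ of degree $m/2$. Consider \eqref{e:poly} with $p(u)=\gamma p_0(\delta u)$, where $\delta$ is a further unknown. The solution just found is a smooth $\F$-point of this variety, at which $\delta$ is a local coordinate. The component through it is therefore a geometrically irreducible curve over $\F$, of degree bounded in terms of $n$. The function $\gamma\delta$ does not vanish identically on it. By the Weil bound, the curve has an $\F$-point with $\gamma\delta\neq0$ once $\F$ is large.
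\end{proof}

\begin{lemma}\label{l:comp}
Let $A=u^k+A_1u^{k-1}+\cdots\in\F[u]$, and let $B,C\in\F[u]$ be odd of degree at most $k-3$. Put $A^-(u)=A(-u)$ and $\Delta=AA^--BC$. There is $\xi_0\in f^\flat+(\fr_0^\flat)^\perp$ in $\so(V^\flat)(\F)$ with the following properties.
\begin{enumerate}
\item[(i)] $(\xi_0,X)=\frac12\tr(\mu X)$ for $X\in\sll_2(\F)$, where $\mu=\diag(-A_1,A_1)$.
\item[(ii)] $\det(u-\xi_0)=\Delta$.
\item[(iii)] With $x=x_1^\flat$, $y=y_1^\flat$ and $R(a,b)=\Delta\,\langle(u-\xi_0)^{-1}a,b\rangle$,
\[
R(x,x)=C,\quad R(y,y)=-B,\quad R(x,y)=A^-,\quad R(y,x)=-A .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write endomorphisms of $V^\flat$ as $k\times k$ matrices of $2\times2$ blocks. Such a matrix $Z$ lies in $\so(V^\flat)$ exactly when
\[
Z_{k+1-j,k+1-i}=-(-1)^{i+j}\operatorname{adj}(Z_{ij}),
\]
where $\operatorname{adj}$ is the adjugate. Let $\xi_0=f^\flat+Z$. Take the two middle diagonal blocks of $Z$ equal to $\mu/2$, and let its other non-zero blocks $Z_{ij}$ have $i\le k/2<j$. Then (i) holds.

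Solve $(u-\xi_0)w=(w_0,0,\dots,0)$ by expressing all blocks of $w$ through the last one, $w_k$. The result is $T(u)w_k=w_0$, where
\[
T(u)=u^{k-2}(u-\mu/2)^2-\sum_{i\le k/2<j}u^{k-1+i-j}Z_{ij}.
\]
The same elimination gives $\det(u-\xi_0)=\det T(u)$. By the symmetry of $Z$, the coefficient of $u^{k-s}$ in $T$ can be chosen to be any scalar matrix for even $s\ge2$, and any traceless matrix for odd $s\ge3$. So we can arrange that
\[
T=\begin{pmatrix}A&B\\C&A^-\end{pmatrix}.
\]
This gives (ii). For $a,b$ in the first block, $\langle(u-\xi_0)^{-1}a,b\rangle$ is the symplectic product of $T^{-1}a$ and $b$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:geo}]
Take $\rho_j$ and $p$ from Lemma \ref{l:poly}. Put $E(u)=u\prod_j(u-\rho_j)=u^n-u^{n-1}+\cdots$. Then
\begin{equation}\label{e:E}
(-1)^nE(u)E(-u)=u^{2n}-u^2q(u)p(u).
\end{equation}
Note that $m+1=k-3$ for both parities of $n$.

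Let $n$ be even. Apply Lemma \ref{l:comp} with $A=E$, $C=cu$ and $B=-c^{-1}up(u)$, and put $\xi=\xi_0$. By \eqref{e:E} we have $\Delta=u^{2n}$, so $\xi$ is nilpotent. Since $\mu=\diag(1,-1)$, property (ii) holds and $\xi$ vanishes on $\fz_0^\flat$. Also $\beta_{x_1}=C$ and $\beta_{x^*}=-B$, which gives (i).

Let $n$ be odd. Put $\kappa=E(1)$, which is non-zero by \eqref{e:E}. Apply Lemma \ref{l:comp} with
\[
A=\frac{E-\kappa}{u-1},\qquad C=-cu,\qquad B=-c^{-1}up(u).
\]
Here $A_1=0$, so $\mu=0$. Define
\[
\xi=\xi_0+x_1\wedge x^*+x_1^\flat\wedge x^*+\kappa\,y_1^\flat\wedge x_1 .
\]
Then $\xi x_1=x_1+x_1^\flat$ and $\xi x^*=-x^*+\kappa y_1^\flat$. So $\xi$ agrees with $f$ on $\fr^\flat$, and (iii) holds.

In the basis $x_1,x^*$, the Schur complement of the $V^\flat$-block of $u-\xi$ is
\[
M=\begin{pmatrix}u-1+\kappa A^-/\Delta&-\kappa^2B/\Delta\\ C/\Delta&u+1-\kappa A/\Delta\end{pmatrix}.
\]
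Hence, by \eqref{e:E},
\begin{align*}
\det(u-\xi)=\Delta\det M&=\bigl((u-1)A+\kappa\bigr)\bigl((u+1)A^--\kappa\bigr)-(u^2-1)BC\\
&=-E(u)E(-u)+u^2q(u)p(u)=u^{2n}.
\end{align*}
So $\xi$ is nilpotent. Finally, $\beta_{x_1}=-\Delta M_{21}=cu$ and $\beta_{x^*}=-\Delta M_{12}=\kappa^2B$, which gives (i).
\end{proof}

\begin{thebibliography}{GGKPS}

\bibitem[BLM]{BLM} V. Blomer, X. Li and S. D. Miller, \emph{A spectral reciprocity formula and non-vanishing for $L$-functions on $\GL(4)\times\GL(2)$}, J. Number Theory \textbf{205} (2019).

\bibitem[CKPS]{CKPS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES \textbf{99} (2004).

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).

\bibitem[Gi]{Gi} D. Ginzburg, \emph{On spin $L$-functions for orthogonal groups}, Duke Math. J. \textbf{77} (1995).

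\bibitem[GJR]{GJR} D. Ginzburg, D. Jiang and S. Rallis, \emph{On the nonvanishing of the central value of the Rankin--Selberg $L$-functions}, J. Amer. Math. Soc. \textbf{17} (2004); part II in \emph{Automorphic representations, $L$-functions and applications: progress and prospects}, de Gruyter, 2005.

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[GGS]{GGS} R. Gomez, D. Gourevitch and S. Sahi, \emph{Whittaker supports for representations of reductive groups}, Ann. Inst. Fourier \textbf{71} (2021); arXiv:1610.00284.

\bibitem[GGKPS]{GGKPS} D. Gourevitch, H. P. A. Gustafsson, A. Kleinschmidt, D. Persson and S. Sahi, \emph{A reduction principle for Fourier coefficients of automorphic forms}, Math. Z. \textbf{300} (2022).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{Exterior square $L$-functions}, in \emph{Automorphic forms, Shimura varieties, and $L$-functions II}, Academic Press, 1990.

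\bibitem[JZ1]{JZ1} D. Jiang and L. Zhang, \emph{Arthur parameters and cuspidal automorphic modules of classical groups}, Ann. of Math. \textbf{191} (2020).

\bibitem[JZ2]{JZ2} D. Jiang and L. Zhang, \emph{On the non-vanishing of the central value of certain $L$-functions: unitary groups}, J. Eur. Math. Soc. \textbf{22} (2020); arXiv:1806.04340.

\bibitem[Ko]{Ko} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. \textbf{48} (1978).

\bibitem[Li]{Li} X. Li, \emph{The central value of the Rankin--Selberg $L$-functions}, Geom. Funct. Anal. \textbf{18} (2009).

\bibitem[MW1]{MW1} C. M\oe glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987).

\bibitem[MW2]{MW2} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

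\bibitem[NV]{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021).

\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES \textbf{134} (2021).

\bibitem[RY]{RY} M. Radziwi{\l}{\l} and L. Yang, \emph{Non-vanishing of twists of $\GL_4(\A_{\mathbb Q})$ $L$-functions}, arXiv:2304.09171.

\bibitem[Ra]{Ra} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. \textbf{152} (2000).

\bibitem[Ro]{Ro} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. \textbf{466}, Springer, 1975.

\bibitem[Se]{Se} N. Seiberg, \emph{Five dimensional SUSY field theories, non-trivial fixed points and string dynamics}, Phys. Lett. B \textbf{388} (1996).

\end{thebibliography}

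\end{document}
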